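\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\eps{\varepsilon}
\def\om{\omega}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Adaptive nonnested remeshing]{Adaptive finite elements with nonnested remeshing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
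Adaptive finite element approximation of the Poisson equation is studied in the case when the mesh is discarded after every step and a new one is generated from a size function. The mesh generator is only required to return a shape regular mesh that has the requested local size up to a constant factor. No two of the finite element spaces need be nested. The method is shown to converge linearly in every dimension, for every polynomial degree and every bulk parameter. It is also shown to be instance optimal among all shape regular meshes. The proofs rest on a one-sided Bernstein estimate of the kind introduced by Lind and Petrushev for nonnested splines.
\end{abstract}


\maketitle

\section{Introduction}\label{sec:intro}

An adaptive finite element method can improve its mesh in two ways. It can subdivide some of the present elements, or it can compute a field of desired element sizes and let a mesh generator build a new mesh from scratch. The first approach has a mature theory of convergence and optimality. The second, known as \emph{remeshing}, has been common in engineering since \cite{PVMZ,ZZ}. Yet we know of no proof that it converges linearly, or that it attains the best possible rate.

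In this article we prove both for the model problem
\begin{equation}\label{poisson}
-\Delta u=f \quad\hbox{in } \Omega,\qquad u\in H^1_0(\Omega),\quad f\in L^2(\Omega),
\end{equation}
where $\Omega\subset\R^d$, $d\ge2$, is a bounded polyhedral Lipschitz domain.

\subsection*{Setting and adaptive tool}

We use continuous piecewise polynomials of degree $r\ge1$ on conforming, shape regular simplicial meshes. A \emph{size function} is a positive $1$-Lipschitz function $g$ on $\overline\Omega$. A mesh \emph{matches} $g$ if the diameter of each element is comparable to the values of $g$ on it.

At step $\ell$ the generator returns an arbitrary mesh $\cT_\ell$ that matches $g_\ell$. We solve the Galerkin equations, compute residual indicators, and mark elements by D\"orfler's rule with a parameter $\theta\in(0,1)$. The next size function $g_{\ell+1}$ is obtained by lowering $g_\ell$ by a factor $\rho\in(0,1)$ on the marked elements and restoring the Lipschitz condition. The mesh $\cT_\ell$ is then thrown away. Precise definitions are given in \S\ref{subsec:meshes}, \S\ref{subsec:estimator} and \S\ref{subsec:algorithm}.

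Let $\cE(\cT)$ be the total error on a mesh $\cT$, that is, the energy error of the Galerkin solution plus the oscillation of $f$. Our first result is that for all $\theta$ and $\rho$, and whatever the generator does, there are $c>0$ and $q<1$ such that
\begin{equation}\label{intro-conv}
\cE(\cT_{\ell+k})\le cq^k\cE(\cT_\ell),\qquad \ell,k\ge0.
\end{equation}
Our second result is that for \emph{every} shape regular mesh $\cT$ of $\Omega$
\begin{equation}\label{intro-opt}
\cE(\cT)\le\cE(\cT_\ell)\quad\Longrightarrow\quad \#\cT_\ell\le c\,(\#\cT+\#\cT_0).
\end{equation}
In particular, the method realizes every algebraic rate that shape regular meshes can achieve. We also justify the equidistribution principle of Babu\v ska and Rheinboldt \cite{BR}: a mesh with nearly equal indicators is nearly optimal, no matter how it was found.

\subsection*{Motivation}

The existing optimality theory, recalled in \S\ref{subsec:nested}, concerns meshes obtained by refining one initial mesh. It uses nestedness three times. Galerkin orthogonality between consecutive solutions makes the energy error decrease. The overlay of two meshes makes it possible to count elements. Finally, the indicators of two discrete solutions are compared by applying an inverse (Bernstein) inequality to their difference.

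All three tools are lost under remeshing. The error may grow from one step to the next, and the overlay of two meshes contains arbitrarily thin slivers. Because of these slivers, if $J(v)$ denotes the scaled norm of the jumps of the derivatives of $v$, then the estimate
\begin{equation}\label{false-Bern}
J(v'-v)\le c\|\nabla(v'-v)\|
\end{equation}
is false for finite element functions $v$, $v'$ on unrelated meshes; see Example~\ref{ex:sliver}.

Lind and Petrushev \cite{LP} met the same obstacle in nonlinear approximation from nonnested splines. Their idea was to give up estimating the smoothness of a difference. Instead they bound the smoothness of one spline by the smoothness of the other plus the distance between the two. This is our starting point. In place of (\ref{false-Bern}) we prove that
\begin{equation}\label{intro-Bern}
J(v')^2\le c\lambda J(v)^2+c\|\nabla(v'-v)\|^2
\end{equation}
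whenever the elements of the mesh of $v'$ are locally at most $\lambda$ times as large as those of the mesh of $v$. It follows that the total error depends, up to constants, only on the local size of a mesh and not on the position of its faces.

Unlike in \cite{LP}, the constant in front of the first term in (\ref{intro-Bern}) is not one, so the estimate cannot simply be iterated. We combine its local form with a locality property of the indicators. Together they let us compare all later steps with a single earlier one, and this replaces orthogonality.

Our analysis is limited to problem (\ref{poisson}), to exact Galerkin solutions, and to isotropic meshes. The size function is kept from step to step and never increases.

\smallskip
\noindent
{\em Useful notation.}
We write $\|\cdot\|_G$ for the norm of $L^2(G)$ and omit $G$ if $G=\Omega$. The measure of $G$ is $|G|$, and $\Pi_r$ is the space of polynomials of degree at most $r$. A simplex $T$ has diameter $h_T$ and barycenter $x_T$. Its facets are its faces of dimension $d-1$. Constants denoted by $c$ may change from line to line. They depend only on $\Omega$, $r$, the parameters $c_0,\kappa,\bar h,\theta,\rho$ introduced below, and any parameter shown as a subscript. They never depend on $f$. We write $a\sim b$ if $a\le cb$ and $b\le ca$.

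\section{Background}\label{sec:background}

\subsection{Regular meshes}\label{subsec:meshes}

Fix $c_0>0$. A \emph{regular mesh} is a conforming partition $\cT$ of $\overline\Omega$ into closed simplices, each of which contains a ball of radius $h_T/c_0$. The \emph{patch} $\om_T$ of $T\in\cT$ is the union of all elements that meet $T$. An element is always understood to come with its mesh, so that its patch is well defined.

We use the following standard consequences of shape regularity in a Lipschitz domain. The patch $\om_T$ has connected interior and consists of at most $c$ elements, all of diameter $\sim h_T$. It contains every point of $\overline\Omega$ within distance $c_1h_T$ of $T$, where $0<c_1\le1$ is a fixed constant. Hence
\begin{equation}\label{grading}
h_{T'}\le c\big(h_T+\dist(T,T')\big),\qquad T,T'\in\cT.
\end{equation}
For a positive function $g$ put $N(g):=\int_\Omega g^{-d}$. By (\ref{grading}), the $1$-Lipschitz function
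$g_\cT(x):=\min_{T\in\cT}\big(h_T+\dist(x,T)\big)$
satisfies
\begin{equation}\label{own-size}
g_\cT\le h_T\le cg_\cT \quad\hbox{on } T,\qquad N(g_\cT)\sim\#\cT.
\end{equation}

Let $\cS(\cT)\subset H^1_0(\Omega)$ be the space of continuous piecewise polynomials of degree at most $r$ over $\cT$. For $w\in H^1(\Omega)$ set
$$
E_T(w):=\inf_{P\in\Pi_r}\|\nabla(w-P)\|_{\om_T}.
$$
The Scott--Zhang operator \cite{SZ} is a linear projection $I:H^1_0(\Omega)\to\cS(\cT)$ such that
\begin{equation}\label{SZ}
\|\nabla(w-Iw)\|_T+h_T^{-1}\|w-Iw\|_T+h_T^{-1/2}\|w-Iw\|_{\partial T}\le cE_T(w).
\end{equation}

\subsection{The residual estimator}\label{subsec:estimator}

For $v\in\cS(\cT)$ let $v_T$ be the polynomial that agrees with $v$ on $T$, and let $\Delta_\cT v$ be the elementwise Laplacian. With $[\cdot]$ denoting jumps and $\partial_\nu$ normal derivatives, put
$$
J_T(v)^2:=\sum_{j=1}^r h_T^{2j-1}\big\|[\partial_\nu^jv]\big\|^2_{\partial T\cap\Omega},
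\qquad J(v)^2:=\sum_{T\in\cT}J_T(v)^2.
$$
If $T'$ shares a facet with $T$, then $v_T-v_{T'}$ vanishes on that facet. Therefore, by scaling and the equivalence of norms on $\Pi_r$,
\begin{equation}\label{jump-equiv}
J_T(v)^2\sim\sum_{T'}\|\nabla(v_T-v_{T'})\|_T^2,
\end{equation}
where $T'$ runs over the elements sharing a facet with $T$.

Let $u_\cT\in\cS(\cT)$ be the Galerkin solution of (\ref{poisson}) and let $e:=u-u_\cT$. The indicators and the local oscillations are
$$
\eta_T^2:=h_T^2\|f+\Delta_\cT u_\cT\|_T^2+J_T(u_\cT)^2,
\qquad
\osc_T:=h_T\inf_{Q\in\Pi_{r-1}}\|f-Q\|_{\om_T}.
$$
For $\cA\subset\cT$ we write $\eta(\cA)^2:=\sum_{T\in\cA}\eta_T^2$. The \emph{total error} is defined by
$$
\cE(\cT)^2:=\|\nabla e\|^2+\sum_{T\in\cT}\osc_T^2.
$$
For $r=1$, $\eta$ is the usual residual estimator. For $r\ge2$ it also contains the higher jumps. The residual is the functional
\begin{equation}\label{residual}
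R(\psi):=\int_\Omega\nabla e\cdot\nabla\psi=\sum_{T\in\cT}r_T(\psi),\qquad\psi\in H^1_0(\Omega),
\end{equation}
where
$$
r_T(\psi):=\int_T(f+\Delta_\cT u_\cT)\psi-\frac12\int_{\partial T\cap\Omega}[\partial_\nu u_\cT]\psi
$$
and $[\partial_\nu u_\cT]$ is the sum of the two outer normal derivatives. Let $\|R\|_{-1,\om_T}$ be the supremum of $R(\psi)$ over all $\psi\in H^1_0(\Omega)$ that vanish outside $\om_T$ and satisfy $\|\nabla\psi\|\le1$.

\begin{lem}\label{lem:apost}
We have $\|\nabla e\|\le c\eta(\cT)$ and $\eta_T\le c\|R\|_{-1,\om_T}+c\osc_T$.
\end{lem}

\begin{proof}
The first estimate is classical. So is the bound of $h_T\|f+\Delta_\cT u_\cT\|_{\om_T}$ and of $h_T^{1/2}\|[\partial_\nu u_\cT]\|_{\partial T\cap\Omega}$ by the right-hand side of the second; see \cite[Chapter 1]{Ve}.

It remains to treat the higher jumps. Let $F=T\cap T'$ be a facet, $v:=u_\cT$, and $W:=v_T-v_{T'}$. A harmonic polynomial with zero Cauchy data on $F$ vanishes. Hence, by scaling,
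$$
\|\nabla W\|_T\le ch_T^{1/2}\|\partial_\nu W\|_F+ch_T\|\Delta W\|_T.
$$
For any $Q\in\Pi_{r-1}$ we have $\Delta W=(\Delta v_T+Q)-(\Delta v_{T'}+Q)$. The norms of a polynomial on $T$ and on $T'$ are equivalent, so
$\|\Delta W\|_T\le c\|f+\Delta_\cT v\|_{\om_T}+c\|f-Q\|_{\om_T}$.
Now use (\ref{jump-equiv}).
\end{proof}

If $\eta(\cT)=0$ for some $\cT$, then $u\in\Pi_r$. We exclude this trivial case from now on.

\subsection{Adaptive methods on nested meshes}\label{subsec:nested}

Convergence of adaptive refinement was proved by D\"orfler \cite{Do} and by Morin, Nochetto and Siebert \cite{MNS}. Optimal rates were obtained by Binev, Dahmen and DeVore \cite{BDD}, with a coarsening step, and by Stevenson \cite{St07}, without one. The formulation in terms of the total error is from \cite{CKNS}, and an axiomatic account is given in \cite{CFPP}. The results without coarsening need a small bulk parameter $\theta$. This restriction was removed only recently, by Diening and Storn \cite{DS}. For maximum marking, see the instance optimality theorem of Diening, Kreuzer and Stevenson \cite{DKS} and the recent work of Li \cite{Li}.

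In these works each mesh is derived from its predecessors, or from the initial mesh, by local subdivision. Optimality is relative to the family of meshes that the refinement rule produces; see \cite{Ga} for the resulting approximation classes. In (\ref{intro-conv})--(\ref{intro-opt}) neither the computed meshes nor the competing ones are restricted in this way.

\section{Comparison of nonnested meshes}\label{sec:comparison}

\subsection{Setting}

We shall compare one mesh with elements drawn from many other meshes.

\begin{defn}\label{def:sub}
Let $\cT$ be a regular mesh and let $\cK$ be a countable family of elements of regular meshes, with repetitions allowed. We say that $\cK$ is \emph{$(\lambda,M)$-subordinate} to $\cT$ if

(a) each point lies in at most $M$ of the patches $\om_K$, $K\in\cK$, and

(b) $h_K\le\lambda h_T$ whenever $K\in\cK$ and $T\in\cT$ meets $\om_K$.
\end{defn}

The local smoothness of the exact solution is measured by
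$$
\beta_K^2:=\inf_{P\in\Pi_r}\Big(\|\nabla(u-P)\|^2_{\om_K}+h_K^2\|f+\Delta P\|^2_{\om_K}\Big),
\qquad \beta(\cK)^2:=\sum_{K\in\cK}\beta_K^2.
$$
These quantities involve no discrete solution. Evidently $E_K(u)\le\beta_K$ and $\osc_K\le\beta_K$.

\subsection{Bernstein type estimate and its consequences}

We first explain why (\ref{false-Bern}) fails.

\begin{ex}\label{ex:sliver}
Let $v$ be the hat function of an interior vertex $a$ of a fixed mesh, and let $F\ni a$ be a facet across which $\nabla v$ jumps. Move $a$ by a small distance $\eps$ transversally to $F$, and let $v'$ be the new hat function. The gradient of $v'-v$ is bounded, and it is $O(\eps)$ outside slivers of total volume $O(\eps)$. Thus $\|\nabla(v'-v)\|^2=O(\eps)$. On the other hand, the jump of $\nabla(v'-v)$ across the displaced facet stays bounded away from zero.
\end{ex}

The following substitute is modeled on the main estimate of \cite{LP}. We shall use it in the local form (\ref{Bern-local}).

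\begin{thm}\label{th:Bern}
Let $\cK$ be $(\lambda,M)$-subordinate to $\cT$, where $\lambda\le\Lambda$, and let $v\in\cS(\cT)$. Then there exist $P_K\in\Pi_r$ such that
\begin{equation}\label{Bern-local}
\sum_{K\in\cK}\Big(\|\nabla(v-P_K)\|^2_{\om_K}+h_K^2\|\Delta_\cT(v-P_K)\|^2_{\om_K}\Big)\le c_\Lambda M\lambda J(v)^2.
\end{equation}
If $\cK=\cT'$ is itself a regular mesh, then for every $v'\in\cS(\cT')$
\begin{equation}\label{Bern-global}
J(v')^2\le c_\Lambda\lambda J(v)^2+c\|\nabla(v'-v)\|^2.
\end{equation}
\end{thm}

The corresponding estimate for the exact solution reads as follows.

\begin{thm}\label{th:compare}
If $\cK$ is $(\lambda,M)$-subordinate to $\cT$ and $\lambda\le\Lambda$, then
$$
\beta(\cK)^2\le c_\Lambda M\lambda^{1/2}\eta(\cT)^2.
$$
\end{thm}

Before proving these theorems we draw a first conclusion.

\begin{cor}\label{cor:equiv}
For every regular mesh, $\eta(\cT)\sim\cE(\cT)\sim\beta(\cT)$. If $\cT'$ is a regular mesh and $h_K\le\lambda h_T$ whenever $K\in\cT'$ meets $T\in\cT$, where $\lambda\le\Lambda$, then
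\begin{equation}\label{reduction}
\eta(\cT')\le c_\Lambda\lambda^{1/4}\eta(\cT).
\end{equation}
\end{cor}

\begin{proof}
Since $\|R\|_{-1,\om_T}\le\|\nabla e\|_{\om_T}$, Lemma~\ref{lem:apost} gives $\eta(\cT)\le c\cE(\cT)$. From $\|\nabla e\|\le\|\nabla(u-Iu)\|$ and (\ref{SZ}) we get $\cE(\cT)\le c\beta(\cT)$. The mesh $\cT$ is $(c,c)$-subordinate to itself, so $\beta(\cT)\le c\eta(\cT)$ by Theorem~\ref{th:compare}. Finally, $\cT'$ is $(c\lambda,c)$-subordinate to $\cT$, and the same theorem yields (\ref{reduction}).
\end{proof}

\subsection{Proof of Theorem~\ref{th:Bern}}

In this proof the constants may depend on $\Lambda$. Fix $K\in\cK$ and let $\cT(K)$ be the set of $T\in\cT$ whose interior meets $\om_K$. Each such $T$ contains a homothetic copy of itself that has diameter $h_K/\Lambda$ and meets $\om_K$. Comparing volumes we get $\#\cT(K)\le c$.

\smallskip
{\em Case 1:} $\cT(K)$ consists of one element $T$. We take $P_K:=v_T$. Then $K$ contributes nothing to (\ref{Bern-local}).

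\smallskip
{\em Case 2:} $\#\cT(K)>1$. The interior of $\om_K$ stays connected when the faces of $\cT$ of dimension $d-2$ are removed. Hence any two members of $\cT(K)$ are joined by a chain in $\cT(K)$ whose consecutive members share a facet that meets $\om_K$. In particular, all members have comparable diameters, and the boundary of each meets $\om_K$.

Let $P_K:=v_{T_0}$ for some $T_0\in\cT(K)$. For $T\in\cT(K)$ the patch $\om_K$ lies in $B(x_T,ch_T)$, and so every $W\in\Pi_r$ satisfies
$$
|\nabla W|^2+h_T^2|\Delta W|^2\le ch_T^{-d}\|\nabla W\|_T^2\quad\hbox{on }\om_K.
$$
We apply this to the differences $v_T-v_{T'}$ along the chains. By (\ref{jump-equiv}) and $h_K\le\Lambda h_T$, the term of (\ref{Bern-local}) that belongs to $K$ is at most
$$
c\sum_{T\in\cT:\ \partial T\cap\om_K\ne\emptyset}|\om_K|\,h_T^{-d}J_T(v)^2.
$$

\smallskip
We now sum over $K$. For fixed $T$, the patches that meet $\partial T$ lie within distance $c\lambda h_T$ of $\partial T$. The sum of their volumes is therefore at most $cM\lambda h_T^d$. This proves (\ref{Bern-local}).

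If $\cK=\cT'$, we may take $M\le c$. For neighbors $K,K'\in\cT'$ write $v'_K-v'_{K'}=(v'_K-P_K)-(v'_{K'}-P_K)$. Then (\ref{jump-equiv}) gives
$$
J_K(v')\le c\|\nabla(v'-P_K)\|_{\om_K}\le c\|\nabla(v-P_K)\|_{\om_K}+c\|\nabla(v'-v)\|_{\om_K}
$$
with $c$ independent of $\Lambda$, and (\ref{Bern-global}) follows from (\ref{Bern-local}). \qed

\subsection{Proof of Theorem~\ref{th:compare}}

We need a small amount of elliptic regularity, which is available in every bounded Lipschitz domain. Put
$$
[\nabla w]_G^2:=\int_G\int_G\frac{|\nabla w(x)-\nabla w(y)|^2}{|x-y|^{d+1/2}}\,dx\,dy.
$$
By a theorem of Jerison and Kenig \cite{JK}, if $w\in H^1_0(\Omega)$ and $\Delta w\in H^{-3/4}(\Omega)$, then $w\in H^{5/4}(\Omega)$ and
\begin{equation}\label{JK}
[\nabla w]_\Omega\le c\|\Delta w\|_{H^{-3/4}(\Omega)}.
\end{equation}

\begin{lem}\label{lem:reg}
Let $B=B(x,t)$ with $x\in\overline\Omega$ and $t\le\diam\Omega$. Suppose that $z\in H^1_0(\Omega)$ satisfies
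$$
\int_\Omega\nabla z\cdot\nabla\psi=\int_\Omega\phi\psi+\sum_{i=1}^n\int_{F_i}\phi_i\psi,
\qquad\psi\in C_c^\infty(2B\cap\Omega),
$$
where each $F_i$ lies in a hyperplane. Let $\cK$ satisfy condition $(a)$ of Definition~\ref{def:sub}, and let $\om_K\subset B$ and $h_K\le\lambda t$ for all $K\in\cK$. Then
$$
\sum_{K\in\cK}\inf_{Q\in\Pi_1}\|\nabla(z-Q)\|_{\om_K}^2
\le cM\lambda^{1/2}\Big(\|\nabla z\|_{4B\cap\Omega}+t\|\phi\|_{2B\cap\Omega}+t^{1/2}\sum_{i=1}^n\|\phi_i\|_{F_i}\Big)^2.
$$
\end{lem}

\begin{proof}
Choose $Q$ so that $\nabla Q$ is the mean of $\nabla z$ over $\om_K$. Then the $K$th term is at most $ch_K^{1/2}[\nabla z]^2_{\om_K}$, and the sum is at most $cM\lambda^{1/2}t^{1/2}[\nabla z]^2_{B\cap\Omega}$.

If $2B\subset\Omega$, let $a$ be the mean of $z$ over $2B$. Otherwise let $a:=0$, and note that the zero extension of $z$ vanishes on a fixed portion of $4B$. In both cases Poincar\'e's inequality gives $\|z-a\|_{2B\cap\Omega}\le ct\|\nabla z\|_{4B\cap\Omega}$.

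Take $\chi\in C_c^\infty(2B)$ with $\chi=1$ on $B$ and $|\nabla^j\chi|\le ct^{-j}$ for $j\le2$. Then $w:=\chi(z-a)\in H^1_0(\Omega)$. Moreover, $-\Delta w$ is the sum of the function $\chi\phi-2\nabla\chi\cdot\nabla z-(z-a)\Delta\chi$ and of the surface densities $\chi\phi_i$ on $F_i$. By the Sobolev and trace embeddings and H\"older's inequality, every $\psi\in C_c^\infty(\Omega)$ satisfies
$$
\|\psi\|_{2B}\le ct^{3/4}\|\psi\|_{H^{3/4}(\R^d)},\qquad
\|\psi\|_{F_i\cap2B}\le ct^{1/4}\|\psi\|_{H^{3/4}(\R^d)}.
$$
Hence (\ref{JK}) yields
$$
[\nabla z]_{B\cap\Omega}\le[\nabla w]_\Omega
\le ct^{3/4}\big(\|\phi\|_{2B\cap\Omega}+t^{-1}\|\nabla z\|_{4B\cap\Omega}\big)+ct^{1/4}\sum_i\|\phi_i\|_{F_i},
$$
and the lemma follows.
\end{proof}

We return to the theorem. Let $P_K$ be the polynomials that Theorem~\ref{th:Bern} provides for $v=u_\cT$. We test the definition of $\beta_K$ with $P=P_K+Q$, where $Q\in\Pi_1$. Since $u=u_\cT+e$ and
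$$
\sum_{K\in\cK}h_K^2\|f+\Delta_\cT u_\cT\|^2_{\om_K}\le M\lambda^2\eta(\cT)^2,
$$
it suffices by (\ref{Bern-local}) to prove that
\begin{equation}\label{e-part}
\sum_{K\in\cK}\inf_{Q\in\Pi_1}\|\nabla(e-Q)\|^2_{\om_K}\le cM\lambda^{1/2}\eta(\cT)^2.
\end{equation}
Fix $\lambda_0>0$ so small that $h_K\le\lambda_0h_T$ implies $\diam\om_K<c_1h_T/8$. If $\lambda>\lambda_0$, we take $Q=0$ and use Lemma~\ref{lem:apost}.

Let $\lambda\le\lambda_0$. For each $T\in\cT$ choose at most $c$ balls $B$ of radius $c_1h_T/4$, centered in $T$, such that the balls $\frac12B$ cover $T$. Then $4B\cap\Omega\subset\om_T$, and every $\om_K$ that meets $T$ lies in one of these balls. We apply Lemma~\ref{lem:reg} to $z=e$ on each of them, using (\ref{residual}). The elements $K$ with $\om_K\cap T\ne\emptyset$ thus contribute at most
$$
cM\lambda^{1/2}\Big(\|\nabla e\|^2_{\om_T}+\sum_{T'\subset\om_T}\eta_{T'}^2\Big).
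$$
Summing over $T$ and using Lemma~\ref{lem:apost} we obtain (\ref{e-part}). \qed

\section{Adaptive remeshing}\label{sec:remeshing}

\subsection{Setting and adaptive tool}\label{subsec:algorithm}

Fix $\kappa\in(0,1]$ and $\bar h>0$.

\begin{defn}
A \emph{size function} is a $1$-Lipschitz function $g:\overline\Omega\to(0,\bar h]$. A regular mesh $\cT$ \emph{matches} $g$ if
$$
\kappa g(x)\le h_T\le\kappa^{-1}g(x)\qquad\hbox{for all } x\in T\in\cT.
$$
\end{defn}

In that case $\#\cT\sim N(g)$. Lipschitz size functions are a standard device in mesh generation \cite{BHF,Ru}. Any other Lipschitz constant reduces to $1$ by rescaling $g$, $\kappa$ and $\bar h$.

We assume that every size function is matched by at least one regular mesh. This holds for suitable $c_0,\kappa,\bar h$ depending on $\Omega$. Indeed, start from a mesh that is admissible for bisection and let $\bar h$ be the least diameter of its elements. Bisect, with conforming closure, as long as some element $T$ has $h_T>\min_Tg$. Every element $T'$ created in such a step satisfies $h_T+\dist(T,T')\le ch_{T'}$ by \cite[Section 5]{St08}, and hence $g\le ch_{T'}$ on $T'$.

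\subsection*{The algorithm}

Let $\theta,\rho\in(0,1)$ and a size function $g_0$ be given. For $\ell=0,1,\dots$ do the following.

\smallskip
(1) Let $\cT_\ell$ be any regular mesh that matches $g_\ell$.

(2) Compute the Galerkin solution on $\cT_\ell$ and the indicators $\eta_T$.

(3) Order the elements by decreasing indicators. Let $\cM_\ell$ be the shortest initial segment with $\eta(\cM_\ell)^2\ge\theta\,\eta(\cT_\ell)^2$.

(4) Set
\begin{equation}\label{update}
g_{\ell+1}:=\min\Big\{g_\ell,\ \min_{T\in\cM_\ell}\varphi_T\Big\},\qquad
\varphi_T(x):=\min_{y\in T}\big(\rho g_\ell(y)+|x-y|\big).
\end{equation}

\smallskip
Thus $g_{\ell+1}$ is the largest $1$-Lipschitz function that is at most $g_\ell$ everywhere and at most $\rho g_\ell$ on the marked elements. In particular,
\begin{equation}\label{monotone}
\rho g_\ell\le g_{\ell+1}\le g_\ell.
\end{equation}
The choice in step (1) may depend on $f$ and on all previous steps in any way. We abbreviate $\eta_\ell:=\eta(\cT_\ell)$ and $N_\ell:=N(g_\ell)$.

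\subsection{Convergence and optimality}

Here are our two main results.

\begin{thm}\label{th:conv}
There exist $c>0$ and $0<q<1$ such that
$$
\cE(\cT_{\ell+k})\le cq^k\cE(\cT_\ell),\qquad\ell,k\ge0.
$$
\end{thm}

\begin{thm}\label{th:opt}
There exists $c^\star>0$ such that for every $\ell\ge0$ and every regular mesh $\cT$ with $\cE(\cT)\le\cE(\cT_\ell)$
$$
\#\cT_\ell\le c^\star(\#\cT+\#\cT_0).
$$
\end{thm}

The constants in both theorems are independent of $f$, of $g_0$, and of the choices made in step (1). Optimal rates follow at once, even with respect to the number of elements generated in all steps together. Let $\sigma_n$ be the infimum of $\cE(\cT)$ over all regular meshes with at most $n$ elements.

\begin{cor}\label{cor:rates}
Let $s>0$. Suppose that $\cE(\cT_0)\le A(\#\cT_0)^{-s}$ and $\sigma_n\le An^{-s}$ for $n\ge\#\cT_0$. Then
$$
\cE(\cT_\ell)\le c_sA\,(\#\cT_0+\dots+\#\cT_\ell)^{-s},\qquad\ell\ge0.
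$$
\end{cor}

\begin{proof}
If $\#\cT_j>2c^\star\#\cT_0$, let $n$ be the largest integer below $\#\cT_j/(2c^\star)$. Then $\cE(\cT_j)\le\sigma_n$ by Theorem~\ref{th:opt}. For the other $j$ we use $\cE(\cT_j)\le c\cE(\cT_0)$. In both cases $\#\cT_j\le c_s(A/\cE(\cT_j))^{1/s}$. We sum over $j\le\ell$ and apply Theorem~\ref{th:conv}.
\end{proof}

The same tools give a criterion that applies to any adaptive strategy, including those that coarsen the mesh or move its vertices.

\begin{thm}\label{th:equi}
Let $\cT$ be a regular mesh with $\max_{T\in\cT}\eta_T^2\le A\,\eta(\cT)^2/\#\cT$. Then $\#\cT\le cA\,\#\cT'$ for every regular mesh $\cT'$ with $\cE(\cT')\le\cE(\cT)$.
\end{thm}

\begin{rem}
The total error enters these statements only through $\cE\sim\eta$. For $r=1$ this equivalence also holds with the elementwise oscillation \cite{Ve}, so the results are valid for the total error of \cite{CKNS}. For $r\ge2$ we take the oscillation over patches. The elementwise oscillation would ignore jumps of $f$ across the facets of a competing mesh, and a size function cannot direct the generator to those facets.
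\end{rem}

The remainder of the article is organized as follows. In \S\ref{subsec:local} we establish the locality of the indicators and deduce Theorem~\ref{th:equi}. Theorems~\ref{th:conv} and \ref{th:opt} are proved in \S\ref{subsec:proof-conv} and \S\ref{subsec:proof-opt}.

\subsection{Locality of the indicators}\label{subsec:local}

Corollary~\ref{cor:equiv} shows that $\eta(\cT)\le c\beta(\cT)$. We need a version of this for subsets of $\cT$. It is in the spirit of the local energy estimates in \cite{NS,DGS}, but the pollution term has to be a small multiple of $\eta(\cT)$, uniformly over all regular meshes.

For elements of one regular mesh put
$$
\delta(T,T'):=|x_T-x_{T'}|+|h_T-h_{T'}|,\qquad
D(T,T'):=1+\frac{\delta(T,T')}{\min\{h_T,h_{T'}\}}.
$$
Since $h_{T'}/h_T\le1+\delta(T,T')/h_T$, we have
$$
1+\frac{\delta(T,T'')}{h_T}\le\Big(1+\frac{\delta(T,T')}{h_T}\Big)\Big(1+\frac{\delta(T',T'')}{h_{T'}}\Big).
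$$
By symmetry this gives
\begin{equation}\label{triangle}
D(T,T'')\le D(T,T')D(T',T'').
\end{equation}
For $\cA\subset\cT$ and $L\ge1$ let $\cA[L]$ be the set of all $T'\in\cT$ such that $D(T,T')\le L$ for some $T\in\cA$. If $D(T,T')\le L$, then $h_T/L\le h_{T'}\le Lh_T$ and $|x_T-x_{T'}|\le Lh_T$. Comparing volumes we get
\begin{equation}\label{count}
\#\cA[L]\le c_L\,\#\cA.
\end{equation}

\begin{thm}\label{th:local}
For every $\eps>0$ there is $L\ge1$ such that for every regular mesh $\cT$ and every $\cA\subset\cT$
$$
\eta(\cA)^2\le c_\eps\,\beta(\cA[L])^2+\eps\,\eta(\cT)^2.
$$
\end{thm}

\noindent
{\bf Splitting of the error.}
For $\cB\subset\cT$ define $z_\cB\in H^1_0(\Omega)$ by
$$
\int_\Omega\nabla z_\cB\cdot\nabla\psi=R_\cB(\psi):=\sum_{T\in\cB}r_T(\psi-I\psi),\qquad\psi\in H^1_0(\Omega).
$$
The map $\cB\mapsto z_\cB$ is additive, and $z_\cT=e$ by Galerkin orthogonality. Each $R_\cB$ vanishes on $\cS(\cT)$. By (\ref{SZ}),
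\begin{equation}\label{RB}
|R_\cB(\psi)|\le c\sum_{T\in\cB}\eta_TE_T(\psi),\qquad\hbox{and hence}\qquad\|\nabla z_\cB\|\le c\eta(\cB).
\end{equation}
In particular, $z_\cB$ is harmonic outside the patches of the elements of $\cB$.

Distant parts of the error are almost orthogonal. The proof is a scale by scale argument of the kind used for wavelet stiffness matrices \cite{CDD}.

\begin{lem}\label{lem:orth}
There is a constant $m_0$ with the following property. If $m\ge m_0$ and $D(T,T')\ge m$ for all $T\in\cB$ and $T'\in\cC$, then
$$
\Big|\int_\Omega\nabla z_\cB\cdot\nabla z_\cC\Big|\le cm^{-1/8}\eta(\cB)\eta(\cC).
$$
\end{lem}

\begin{proof}
For $i\in\mathbb Z$ let $\cB_i$ and $\cC_i$ consist of the elements of $\cB$ and $\cC$ with diameter in $(2^{-i-1},2^{-i}]$. Consider nonempty $\cB_i$ and $\cC_j$ with $i\le j$; the case $i>j$ is symmetric.

Let $T\in\cB_i$, $T'\in\cC_j$, and $a:=\dist(x_{T'},\om_T)$. By (\ref{grading}), applied to the element of $\om_T$ nearest to $x_{T'}$, we have $h_T\le c(h_{T'}+a)$. Therefore $\delta(T,T')\le c(h_{T'}+a)$, and $D(T,T')\ge m$ implies $m2^{-j}\le c(2^{-j}+a)$. If $m_0$ is large, it follows that
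$$
a\ge4t,\qquad\hbox{where}\quad t:=c_2\max\{2^{-i},m2^{-j}\}
$$
and $c_2>0$ does not depend on $m$. Thus $z:=z_{\cB_i}$ is harmonic in $B(x_{T'},4t)\cap\Omega$ for every $T'\in\cC_j$. After increasing $m_0$ we also have $\om_{T'}\subset B(x_{T'},t/2)$.

Choose a maximal $t/2$-separated subset of $\{x_{T'}:T'\in\cC_j\}$ and consider the balls $B$ of radius $t$ around its points. Every $\om_{T'}$ lies in one of them, and the balls $4B$ have bounded overlap. Lemma~\ref{lem:reg} and (\ref{RB}) give
$$
\sum_{T'\in\cC_j}E_{T'}(z)^2\le c(2^{-j}/t)^{1/2}\|\nabla z\|^2\le c(2^{-j}/t)^{1/2}\eta(\cB_i)^2.
$$
Here $2^{-j}/t\le cm^{-1/2}2^{-|i-j|/2}$. Using (\ref{RB}) again we obtain
$$
\Big|\int_\Omega\nabla z_{\cB_i}\cdot\nabla z_{\cC_j}\Big|=|R_{\cC_j}(z)|
\le cm^{-1/8}2^{-|i-j|/8}\eta(\cB_i)\eta(\cC_j).
$$
It remains to sum over $i$ and $j$ by Young's convolution inequality.
\end{proof}

\noindent
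{\em Proof of Theorem~\ref{th:local}.}
Let $m\ge m_0$ be an integer so large that $D(T,T')\le m$ whenever $\om_T$ meets $\om_{T'}$. The sets $\cA[m^{k+1}]\setminus\cA[m^k]$, $1\le k\le m$, are disjoint. Hence one of them, say $\cZ$, satisfies $\eta(\cZ)^2\le\eta(\cT)^2/m$. With the corresponding $k$ put
$$
\cB:=\cA[m^k],\qquad\cC:=\cT\setminus\cA[m^{k+1}].
$$
By (\ref{triangle}), Lemma~\ref{lem:orth} applies to $\cB$ and $\cC$. We have $z_\cB=e-z_\cZ-z_\cC$ and $R_\cB(e)=R_\cB(u)$. Therefore, by (\ref{RB}),
\begin{align*}
\|\nabla z_\cB\|^2&=R_\cB(u)-\int_\Omega\nabla z_\cB\cdot\nabla z_\cZ-\int_\Omega\nabla z_\cB\cdot\nabla z_\cC\\
&\le c\eta(\cT)\beta(\cB)+cm^{-1/8}\eta(\cT)^2.
\end{align*}
Let $T\in\cA$ and let $\psi$ vanish outside $\om_T$. Then $E_{T'}(\psi)=0$ for $T'\notin\cB$, and so $R(\psi)=R_\cB(\psi)$. Consequently $\|R\|_{-1,\om_T}\le\|\nabla z_\cB\|_{\om_T}$, and Lemma~\ref{lem:apost} gives
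$$
\eta(\cA)^2\le c\|\nabla z_\cB\|^2+c\beta(\cA)^2
\le c\eta(\cT)\beta(\cB)+c\beta(\cB)^2+cm^{-1/8}\eta(\cT)^2.
$$
We choose $m$ with $cm^{-1/8}\le\eps/2$, set $L:=m^m$, and apply the arithmetic-geometric mean inequality to the first term. \qed

\medskip

We next show that the part of a mesh which is much finer than a good competitor carries little of the estimator.

\begin{lem}\label{lem:far}
Let $\eps>0$ and $A\ge1$. For every regular mesh $\cT'$ there is a positive $1$-Lipschitz function $g^*$ with $N(g^*)\le c_{\eps,A}\#\cT'$ and the following property. If $\cT$ is a regular mesh with $\eta(\cT')\le A\eta(\cT)$, then
$$
\cF:=\{T\in\cT:h_T\le g^*(x_T)\}\qquad\hbox{satisfies}\qquad\eta(\cF)^2\le\eps\,\eta(\cT)^2.
$$
\end{lem}

\begin{proof}
Take $L$ from Theorem~\ref{th:local} for $\eps/2$. Let $\cT^*$ match $\lambda g_{\cT'}$, where $\lambda\le1$ is so small that this is a size function, and put $g^*:=\tau g_{\cT^*}$ with $\tau\le1/(2L)$. The numbers $\lambda$ and $\tau$ will depend only on $\eps$ and $A$, so the bound for $N(g^*)$ follows from (\ref{own-size}). By (\ref{reduction}), $\eta(\cT^*)\le c\lambda^{1/4}\eta(\cT')$.

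Let $K\in\cF[L]$, say $D(T,K)\le L$ with $T\in\cF$. Then $\om_K\subset B(x_T,cLh_T)$ and $h_T\le\tau g_{\cT^*}(x_T)$. If $cL\tau\le1/2$, then on $\om_K$
$$
g_{\cT^*}\ge\tfrac12g_{\cT^*}(x_T)\ge h_T/(2\tau)\ge Lh_T\ge h_K.
$$
By (\ref{own-size}), $\cF[L]$ is $(1,c)$-subordinate to $\cT^*$. Theorems~\ref{th:local} and \ref{th:compare} now give
$$
\eta(\cF)^2\le c_\eps\eta(\cT^*)^2+\frac\eps2\eta(\cT)^2\le\Big(c_\eps\lambda^{1/2}A^2+\frac\eps2\Big)\eta(\cT)^2,
$$
and we choose $\lambda$ small enough.
\end{proof}

\noindent
{\em Proof of Theorem~\ref{th:equi}.}
We have $\eta(\cT')\le c\eta(\cT)$. Apply Lemma~\ref{lem:far} with this constant and $\eps=1/2$. If $T\notin\cF$, then $g^*\le2h_T$ on $T$, so $\int_T(g^*)^{-d}$ is bounded below. Hence $\#(\cT\setminus\cF)\le cN(g^*)\le c\#\cT'$, and
$$
\tfrac12\eta(\cT)^2\le\eta(\cT\setminus\cF)^2\le c\,\#\cT'\cdot A\,\eta(\cT)^2/\#\cT.
$$
This is the claimed estimate. \qed

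\subsection{Proof of linear convergence (Theorem~\ref{th:conv})}\label{subsec:proof-conv}

Take $L$ from Theorem~\ref{th:local} for $\eps=\theta/2$. The marking rule then gives
\begin{equation}\label{marked-beta}
\eta_j^2\le c\,\beta(\cM_j[L])^2,\qquad j\ge0.
\end{equation}
Fix $\ell$. We shall compare the sets $\cM_j[L]$, $j\ge\ell$, with $\cT_\ell$ all at once.

\smallskip
\noindent
{\bf Sorting by depth.}
For $n\ge0$ let $\cK_n$ be the family of all $K\in\cM_j[L]$, $j\ge\ell$, such that
$$
2^{-n-1}<g_j(x_K)/g_\ell(x_K)\le2^{-n}.
$$
An element that occurs for several $j$ is counted each time. By (\ref{monotone}) these families exhaust the sets $\cM_j[L]$, $j\ge\ell$.

Let $K\in\cK_n$ come from step $j$. For $x,y\in\om_K$ we have $|x-y|\le ch_K\le cg_j(y)\le cg_\ell(y)$, and so $g_\ell(x)\le cg_\ell(y)$. Consequently
\begin{equation}\label{depth}
h_K\sim2^{-n}g_\ell(y),\qquad y\in\om_K.
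\end{equation}
Since $\cT_\ell$ matches $g_\ell$, condition (b) of Definition~\ref{def:sub} holds for $\cK_n$ and $\cT_\ell$ with $\lambda=c2^{-n}$.

\smallskip
\noindent
{\bf Bounded overlap.}
Fix $y\in\overline\Omega$ and put $t:=2^{-n}g_\ell(y)$. Suppose that $K\in\cK_n$ comes from step $j$ and $y\in\om_K$. By (\ref{depth}) there is $T\in\cM_j$ with $D(T,K)\le L$ and
\begin{equation}\label{pairs}
h_T\sim t,\qquad T\subset B(y,ct).
\end{equation}
We count the pairs $(j,T)$ with $T\in\cM_j$ that satisfy (\ref{pairs}). At every $x\in T$ we have $g_j(x)\sim t$ and $g_{j+1}(x)\le\rho g_j(x)$. The sequence $g_j(x)$ is nonincreasing, so for fixed $x$ this happens for at most $c$ values of $j$. Hence the volumes of these simplices add up to at most $ct^d$, and there are at most $c$ pairs. By (\ref{count}), $y$ lies in at most $c$ of the patches $\om_K$, $K\in\cK_n$.

\smallskip
\noindent
{\bf Summation.}
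We have shown that $\cK_n$ is $(c2^{-n},c)$-subordinate to $\cT_\ell$. From (\ref{marked-beta}) and Theorem~\ref{th:compare} we obtain
$$
s_\ell:=\sum_{j\ge\ell}\eta_j^2\le c\sum_{n\ge0}\beta(\cK_n)^2\le c\sum_{n\ge0}2^{-n/2}\eta_\ell^2\le c_3\eta_\ell^2,
$$
where $c_3>1$. We conclude as in \cite{CFPP}. Since $s_{\ell+1}=s_\ell-\eta_\ell^2\le(1-1/c_3)s_\ell$,
\begin{equation}\label{linear}
\eta_{\ell+k}^2\le c_3(1-1/c_3)^k\eta_\ell^2.
\end{equation}
In view of Corollary~\ref{cor:equiv} the proof is complete. \qed

\subsection{Proof of instance optimality (Theorem~\ref{th:opt})}\label{subsec:proof-opt}

Let $t_j:=\min_{T\in\cM_j}\eta_T^2$. This number is positive by the marking rule. We first show that the thresholds $t_j$ cannot often be small.

\begin{lem}\label{lem:amort}
For every $\ell\ge0$ we have $\sum_{j<\ell}\eta_j^2/t_j\le cN_\ell$.
\end{lem}

\begin{proof}
Take $L$ from Theorem~\ref{th:local} for $\eps=(1-\theta)/4$, and let $m\ge1$ be an integer to be fixed shortly. Denote by $\cZ$ the set of all $T\in\cT_j$ such that $g_{j+m}\le g_j/2$ at some point of $\om_T$.

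The family $\cT_j\setminus\cZ$ is $(c,c)$-subordinate to $\cT_{j+m}$, with $c$ independent of $m$. The set $\cA:=\cT_j\setminus\cZ[L]$ satisfies $\cA[L]\subset\cT_j\setminus\cZ$. Thus Theorems~\ref{th:local} and \ref{th:compare} yield
$$
\eta(\cA)^2\le c\eta_{j+m}^2+\frac{1-\theta}4\eta_j^2\le\frac{1-\theta}2\eta_j^2,
$$
where we have used (\ref{linear}) and fixed $m$ large enough.

By the minimality of $\cM_j$, the sum of $\eta_T^2$ over the elements with $\eta_T^2\le t_j$ exceeds $(1-\theta)\eta_j^2$. At most $(1-\theta)\eta_j^2/2$ of this sum comes from $\cA$. Hence, by (\ref{count}),
\begin{equation}\label{Z-lower}
\frac{1-\theta}2\eta_j^2\le t_j\,\#\cZ[L]\le ct_j\,\#\cZ.
\end{equation}

For $T\in\cZ$ choose $x\in\om_T$ with $g_{j+m}(x)\le g_j(x)/2$, and put $G_T:=B(x,c_4h_T)\cap\Omega$. If $c_4$ is small, then $c_4h_T\le g_j(x)/8$ and the sets $G_T$ have bounded overlap. On $G_T$ we have $g_{j+m}\le\frac58g_j(x)$ and $g_j\ge\frac78g_j(x)$. Since $|G_T|\sim g_j(x)^d$, the integral of $g_{j+m}^{-d}-g_j^{-d}$ over $G_T$ is bounded below. This function is nonnegative on $\Omega$, and so $\#\cZ\le c(N_{j+m}-N_j)$. Together with (\ref{Z-lower}) and (\ref{monotone}) this gives
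$$
\sum_{j<\ell}\eta_j^2/t_j\le c\sum_{j<\ell}(N_{j+m}-N_j)\le cmN_{\ell+m}\le cm\rho^{-dm}N_\ell,
$$
as claimed.
\end{proof}

Now let $\cT$ be a regular mesh with $\cE(\cT)\le\cE(\cT_\ell)$. By Corollary~\ref{cor:equiv} and (\ref{linear}) there is a constant $A$ such that $\eta(\cT)\le A\eta_j$ for all $j\le\ell$. Let $\eps>0$, to be chosen below. Lemma~\ref{lem:far} provides a single function $g^*$ with $N(g^*)\le c_\eps\#\cT$ such that the sets
$$
\cF_j:=\{T\in\cT_j:h_T\le g^*(x_T)\},\qquad j\le\ell,
$$
satisfy $\eta(\cF_j)^2\le\eps\eta_j^2$. Hence $\#(\cM_j\cap\cF_j)\le\eps\eta_j^2/t_j$, and by Lemma~\ref{lem:amort}
\begin{equation}\label{few}
\sum_{j<\ell}\#(\cM_j\cap\cF_j)\le c\eps N_\ell.
\end{equation}

In place of an overlay of meshes we use the functions
$$
\tilde g_j:=\min\{g_j,\ \tfrac12\rho\kappa g^*\}.
$$
By (\ref{update}), $\tilde g_{j+1}$ is the minimum of $\tilde g_j$ and of the functions $\varphi_T$, $T\in\cM_j$. Therefore
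\begin{equation}\label{increment}
N(\tilde g_{j+1})-N(\tilde g_j)\le\sum_{T\in\cM_j}\int_\Omega\big(\varphi_T^{-d}-\tilde g_j^{-d}\big)_+.
\end{equation}

\smallskip
{\em Case 1:} $T\in\cM_j\setminus\cF_j$. For $y\in T$ we have $g^*(y)\le2h_T\le2g_j(y)/\kappa$. Hence
$$
\tfrac12\rho\kappa g^*(x)\le\rho g_j(y)+|x-y|,\qquad x\in\overline\Omega.
$$
Thus $\tilde g_j\le\varphi_T$, and $T$ contributes nothing to (\ref{increment}).

\smallskip
{\em Case 2:} $T\in\cM_j\cap\cF_j$. We have $\varphi_T(x)\ge\rho\kappa h_T+\dist(x,T)$ and $\tilde g_j(x)\le\kappa^{-1}h_T+\dist(x,T)$. By the mean value theorem the contribution of $T$ is at most
$$
c\int_{\R^d}h_T\big(h_T+\dist(x,T)\big)^{-d-1}dx\le c.
$$
This bound plays the role of the closure estimate of \cite{BDD}.

\smallskip
We sum (\ref{increment}) over $j<\ell$ and use (\ref{few}) to arrive at
$$
N_\ell\le N(\tilde g_\ell)\le N(\tilde g_0)+c\eps N_\ell\le N_0+c_\eps\#\cT+c\eps N_\ell.
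$$
The constant $c$ in the last term does not depend on $\eps$, so we may choose $\eps$ with $c\eps\le1/2$. Since $N_j\sim\#\cT_j$, Theorem~\ref{th:opt} follows. \qed

\end{document}
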